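# A Type I bound on the swirl alone rules out axisymmetric Navier–Stokes blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an axisymmetric suitable weak solution of the three-dimensional Navier–Stokes equations is regular at the space-time origin if $|u_\theta|\le C/\sqrt{-t}$. The constant $C$ is arbitrary, the bound is needed only in an arbitrarily thin region $r<\eta\sqrt{-t}$, and nothing is assumed about the other two velocity components. As consequences, each of the conditions $|\omega_z|\le C/(-t)$ and $u_r/r\ge -C/(-t)$ implies regularity. This excludes all axisymmetric singularities, Type II ones included, whose vorticity grows at the self-similar rate.

## 1. Introduction

Let $(u,p)$ be an axisymmetric suitable weak solution [2] of
$$\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \operatorname{div}u=0$$
in $\{r<1,\ |z|<1\}\times(-1,0)$, where $x=(x_h,z)$ and $r=|x_h|$. Write
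$$u=b+u_\theta e_\theta,\qquad b=u_re_r+u_ze_z,\qquad \Gamma=ru_\theta,\qquad \omega=\operatorname{curl}u .$$
A point is *regular* if $u$ is essentially bounded in a backward parabolic cylinder with vertex at that point.

Flows without swirl are regular [7, 16]. With swirl the problem is open, and a central question is how singular the swirl must be at a blow-up.

### Previous results

One group of results assumes control of the meridional velocity $b$, which is the drift in the equation for $\Gamma$.

* Chen–Strain–Tsai–Yau [3] and Koch–Nadirashvili–Seregin–Šverák [6] excluded pointwise Type I blow-up. Seregin and Šverák [13] needed only $|b|\le C/\sqrt{-t}$. Pan [11] allowed a doubly logarithmic loss in a bound on $r|b|$.
* Seregin [12] excluded Type I blow-up in the sense of scale-invariant local energies.
* Q. S. Zhang [18] proved regularity if $u_r\ge -C/\sqrt{-t}$. Z. Zhang [19] proved it if $\inf ru_r>-2$.
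* Constantin, Ignatova and Vicol [5] excluded Type II blow-up with $|u|\le C\ell/(-t)$ and $|\nabla^2u|\le C/((-t)\ell)$, for a shrinking, doubling length $\ell(t)\gg\sqrt{-t}$.

A second group assumes control of the swirl only.

* Chen, Fang and Zhang [4] proved Serrin-type criteria for $r^\gamma u_\theta$, $0\le\gamma<1$.
* Lei–Zhang [9], Wei [17] and Palasek [10] proved criteria of the form $|\Gamma|\le c|\log r|^{-k}$, with $k=2$, $3/2$ and $5/4$ respectively.
* Shahmurov [14] proved regularity if $\limsup(-t)\|u_\theta\|_\infty^2<1/6$. He also treated $u_r/r\ge-c/(-t)$ for $c<\frac12+\frac16\|\Gamma\|_\infty^{-2}$.

Every condition on the swirl in the second group contains smallness at small scales, either explicitly or through integrability or decay. To my knowledge, a large Type I bound on the swirl was not known to prevent blow-up.

### New results

For $0<\eta\le\frac12$ let
$$\Pi_\eta=\{r<\eta\sqrt{-t},\ |z|<\eta,\ -\eta^2<t<0\},$$
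and let $\Pi_\eta(t)$ be its time slices.

**Theorem 1.** *The origin is regular if, for some $\eta$ and some finite $C$, one of the following holds in $\Pi_\eta$:*

* **(a)** $|u_\theta|\le C/\sqrt{-t}$;
* **(b)** $|\omega_z|\le C/(-t)$;
* **(c)** $u_r/r\ge -C/(-t)$, *or more generally* $ru_r\ge-2+\alpha$ *for some* $\alpha>0$;
* **(d)** $|\Gamma|\le C\big(\log(e\sqrt{-t}/r)\big)^{-k}$ *for some* $k>2$;
* **(e)** $\|r^\gamma u_\theta(t)\|_{L^q(\Pi_\eta(t))}\le C(-t)^{-(1-\gamma-3/q)/2}$ *for some* $\gamma\ge0$ *and* $3<q\le\infty$ *with* $\gamma+3/q<1$.

All five are deduced from the following criterion and its proof. It is a large, scale-invariant version of the form-boundedness idea of Lei and Zhang [9].

**Theorem 2.** *Suppose that for some $\eta$ and every $\varepsilon>0$ there is $C_\varepsilon$ such that*
$$\int_{\Pi_\eta(t)}\frac{|u_\theta|}{r}f^2\,dx\le\varepsilon\int|\nabla f|^2dx+\frac{C_\varepsilon}{-t}\int f^2dx\tag{H}$$
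*for a.e. $t\in(-\eta^2,0)$ and all axisymmetric $f\in H^1(\mathbb R^3)$. Then the origin is regular.*

Parts (a) and (c) remove the size restrictions in the two pointwise criteria of [14]. Part (c) contains the criteria of [18] (shrink $\eta$) and [19]. The bounds of [5] quoted above interpolate to $|\nabla u|\le C/(-t)$, so that theorem follows from either (b) or (c). Part (e) reaches the borderline rates of [4], which just fail to be integrable in time, with no smallness.

In particular, every axisymmetric singularity has a core much thinner than the parabolic scale. There must be points tending to the singularity with $r/\sqrt{-t}\to0$ and $ru_r\le-2+o(1)$.

The full regularity problem remains open, as does regularity under absolute smallness of $\Gamma$. Condition (d) neither implies nor follows from the condition in [10].

### Idea of the proof

We show that (H) forces $|b|\le C/\sqrt{-t}$. The usual energy estimate for $\omega_\theta/r$ and $\omega_r/r$, from [4, 9], loses a large power of $-t$, so we use a uniformly local version.

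In similarity variables, the swirl produces a bounded amount of $(\omega_\theta/r)^2$ per unit time and per unit length of the axis. A flow of speed $L$ could collect the output of a segment of length $L$. Placed in a thin ring of radius $L$, that output would again induce speed $L$. The natural bootstrap is therefore exactly borderline, with a large constant.

The main step, Proposition 9, shows that this collection cannot happen when $L$ is large. Vorticity moves at speed comparable to $L$ only where it is both concentrated and away from the axis, whereas it is created diffusely along the axis.

## 2. Tools and a first reduction

We use four known facts.

**(F1)** [2, 8]; see also [12]. The singular set, including its points at $t=0$, is relatively closed, lies on the axis, and has zero one-dimensional parabolic Hausdorff measure. Off this set, all spatial derivatives of $u$ are continuous.

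**(F2)** [13]. If $|b|\le C/\sqrt{T-t}$ in a backward parabolic cylinder with vertex $(x_0,T)$ on the axis, then $(x_0,T)$ is regular.

**(F3)** [4, 17]. For axisymmetric $\Omega\in C_c^\infty(\mathbb R^3)$ put
$$v=\operatorname{curl}(-\Delta)^{-1}(r\Omega e_\theta),\qquad U=v_r/r.\tag{2.1}$$
Then $\|\nabla U\|_2\le C\|\Omega\|_2$ and $\|\nabla^2U\|_2\le C\|\partial_z\Omega\|_2$.

**(F4)** [1]. Let $f$ be a solution, continuous up to the top, of $\partial_tf-\Delta f+\beta\cdot\nabla f=\operatorname{div}F+g$ in a unit backward cylinder. At the vertex,
$$|f|\le C(\|f\|_{L^2}+\|F\|_\infty+\|g\|_\infty),$$
where $C$ depends only on an upper bound for $\|\beta\|_{L^4_tL^\infty_x}$.

We also use the planar logarithmic Hardy inequality, integrated in $z$:
$$\int_{r<1}\frac{f^2}{r^2\log^2(e/r)}\,dx\le C\|f\|_{H^1}^2.\tag{2.2}$$

### Conditions (a), (b), (d), (e) imply (H)

Since $\Gamma=\int_0^r\omega_zr'dr'$ at regular times, (b) implies (a). Clearly (a) implies (d).

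To check (H), rescale so that $-t=1$. Under (d), apply (2.2) for small $r$ and use the boundedness of $|u_\theta|/r$ elsewhere. Under (e), set $\lambda=1-\frac3{2q}$ and $\gamma'=\frac{1+\gamma}{2\lambda}<1$. Hölder's inequality bounds the left side of (H) by
$$C\|r^{-\gamma'}f\|_2^{2\lambda}\|f\|_6^{2-2\lambda}.$$
By (2.2), $\|r^{-\gamma'}f\|_2\le\varepsilon\|\nabla f\|_2+C_\varepsilon\|f\|_2$, and (H) follows.

### Reduction to a first singular time

Suppose the origin is singular. By (F1), the projections of the singular set onto the $z$-axis and the $t$-axis are null sets. Choose $-\eta<z_-<0<z_+<\eta$ and $t_0\in(-\eta^2,0)$ outside these projections, and put
$$\mathcal O=\{r<\tfrac12,\ z_-<z<z_+\}.$$
Let $T\in(t_0,0]$ be the first time after $t_0$ at which $\overline{\mathcal O}$ contains a singular point. That point lies in $\mathcal O$.

Since $T-t\le-t$, hypotheses (H) and (c) remain true in $\mathcal O$ with $T-t$ in place of $-t$. Translate time so that $T=0$. Then the following hold.

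**(S1)** All spatial derivatives of $u$ are continuous on $\overline{\mathcal O}\times[t_0,0)$. Near $\partial\mathcal O$ they are bounded uniformly in time.

**(S2)** $|\Gamma|\le M$ on $\mathcal O\times[t_0,0)$. This is the maximum principle for
$$\Big(\partial_t+b\cdot\nabla-\Delta+\frac2r\partial_r\Big)\Gamma=0,\qquad\Gamma|_{r=0}=0.\tag{2.3}$$

**(S3)** Inequality (H) holds with $\mathcal O$ in place of $\Pi_\eta(t)$, for all $t\in[t_0,0)$.

Under (H), property (S3) follows from continuity and the bound $|u_\theta|/r\le M/(\eta^2(-t))$ for $r\ge\eta\sqrt{-t}$.

Under (c), shrinking $\eta$ at the outset if necessary, we may assume $ru_r\ge-2+\alpha$ with $0<\alpha\le1$. The operator in (2.3), applied to $\bar\Gamma=(r/\sqrt{-t})^\alpha$, gives
$$\alpha\bar\Gamma\Big(\frac1{2(-t)}+\frac{ru_r+2-\alpha}{r^2}\Big)>0 .$$
By (S1) and (S2), $|\Gamma|\le C\bar\Gamma$ on the parabolic boundary of $\{x\in\mathcal O,\ 0<r<\eta\sqrt{-t},\ t>t_0\}$. By comparison, the same holds inside. This gives (d) there, and hence (S3).

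By (F2), both theorems now follow from the next proposition, whose proof occupies the rest of the paper.

**Proposition 3.** *Under (S1)–(S3), $|b|\le C/\sqrt{-t}$ on every compact subset of $\mathcal O$.*

## 3. The localized system

Let $\Delta_5=\Delta+\frac2r\partial_r$. The standard vorticity equations [4] can be written as
$$(\partial_t+b\cdot\nabla-\Delta_5)\frac{\omega_\theta}r=\partial_z\frac{\Gamma^2}{r^4}=-2\frac{u_\theta}r\frac{\omega_r}r,$$
$$(\partial_t+b\cdot\nabla-\Delta_5)\frac{\omega_r}r=\operatorname{div}\Big(u_\theta e_\theta\times\nabla\frac{u_r}r\Big).$$

Choose an axisymmetric $\zeta\in C_c^\infty(\mathcal O)$ with $0\le\zeta\le1$. Take it equal to $1$ outside a thin neighbourhood of $\partial\mathcal O$ in which the uniform bounds of (S1) hold. Put
$$\Omega=\zeta\omega_\theta/r,\qquad J=\zeta\omega_r/r,$$
and define $v,U$ by (2.1).

Since $r\Omega e_\theta=\operatorname{curl}(\zeta b)-\nabla\zeta\times b$, the field $b-v$ is bounded in $L^\infty_tL^2(\mathcal O)$. It is divergence free, and its curl $(1-\zeta)\omega_\theta e_\theta$ has bounded derivatives of all orders. By interior elliptic estimates, all derivatives of $b-v$ are bounded on compact subsets of $\mathcal O$, uniformly in time.

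Cut off the stream function of $b-v$. This gives an axisymmetric, swirl-free, divergence-free field $h$, supported in $\mathcal O$ and with uniformly bounded derivatives, such that
$$B:=v+h\quad\text{equals }b\text{ near }\operatorname{supp}\zeta .$$
With $O(1)$ denoting bounded functions supported in $\mathcal O$, we have on all of $\mathbb R^3$
$$(\partial_t+B\cdot\nabla-\Delta_5)\Omega=\partial_z(\zeta\Gamma^2/r^4)+O(1)=-2(u_\theta/r)J+O(1),\tag{3.1}$$
$$(\partial_t+B\cdot\nabla-\Delta_5)J=\operatorname{div}\big(\zeta u_\theta e_\theta\times\nabla(U+h_r/r)\big)+O(1).$$
Let $r_0\in(0,\frac14)$ be a parameter, to be fixed in Lemma 7. We use the second form of (3.1) for $r<r_0\sqrt{-t}$ and the first form elsewhere.

### Similarity variables

Let $\delta=\sqrt{-t}\le1$ and $s=-\log(-t)\in[s_0,\infty)$. Use $x/\delta$ as the space variable. Multiply $\Omega,J$ by $\delta^3$, $U$ by $\delta^2$, and $B,v,h$ by $\delta$. **We keep the same letters for the rescaled objects.** Relation (2.1) is unchanged.

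Let $V$ be $\delta^2\mathbf 1_{\mathcal O}|u_\theta|/r$, expressed in the new variables. Put
$$\langle r\rangle=(1+r^2)^{1/2},\qquad w=\langle r\rangle^{-4},\qquad\mathcal L=\partial_s+(B+\tfrac x2)\cdot\nabla-\Delta_5 .$$
Since $\delta\le C\langle r\rangle^{-1}$ on the rescaled $\mathcal O$, we obtain
$$(\mathcal L+\tfrac32)\Omega=aJ+\partial_zF+f_1,\qquad(\mathcal L+\tfrac32)J=\operatorname{div}G+f_2,\tag{3.2}$$
where
$$|a|\le2V\mathbf 1_{r<r_0},\qquad|F|+|f_1|+|f_2|\le C(r_0)w,\qquad|h|+|h_r/r|\le C,$$
$$V\le M/r^2,\qquad|G|^2\le CV\big(|\nabla U|^2+\langle r\rangle^{-6}\big).\tag{3.3}$$
The constant in (3.3) does not depend on $r_0$.

Property (S3) becomes $\int Vf^2\le\varepsilon\|\nabla f\|_2^2+C_\varepsilon\|f\|_2^2$. Hence, for axisymmetric $f$,
$$\int Vf^2\le C\|f\|_{H^1}^2,\qquad\int_{r<r_0}Vf^2\le\varepsilon(r_0)\|f\|_{H^1}^2,\qquad\lim_{r_0\to0}\varepsilon(r_0)=0.\tag{3.4}$$
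To see the second bound, apply (S3) to $\xi f$, where $\xi=1$ for $r\le r_0$, $\xi=0$ for $r\ge\sqrt{r_0}$, and $\xi$ is linear in $\log r$ in between. By (2.2), $\|\nabla(\xi f)\|_2\le C\|f\|_{H^1}$ and $\|\xi f\|_2^2\le Cr_0(\log r_0)^2\|f\|_{H^1}^2$.

### An energy density

We need to control both $\Omega^2$ and $|\Omega|^{3/2}$. Set
$$W=(\Omega^2+w^2)^{1/2},\qquad E=\Omega^2+W^{3/2}.$$
Then $E\ge\Omega^2+|\Omega|^{3/2}$ and $E\ge\langle r\rangle^{-6}$.

**Lemma 4.** *There is a function $\tilde F$ with $|\tilde F|\le CE$ such that*
$$(\mathcal L+\tfrac{11}5)E+|\nabla\Omega|^2\le\partial_z\tilde F+10V\mathbf 1_{r<r_0}|\Omega J|+C\langle r\rangle^{-6}(1+|U|),\tag{3.5}$$
$$(\mathcal L+\tfrac{11}5)J^2+|\nabla J|^2\le\operatorname{div}(2JG)+|G|^2+C\langle r\rangle^{-6}.\tag{3.6}$$
*The constants may depend on $r_0$.*

*Proof.* Inequality (3.6) follows from (3.2) and Young's inequality.

For (3.5), regard $E$ as a function of $(\Omega,w)$. The Hessian of $W^{3/2}$ has eigenvalues $\frac34W^{-1/2}$ and $\frac32W^{-1/2}$. Therefore
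$$\mathcal LE\le E_\Omega\mathcal L\Omega+E_w\mathcal Lw-(2+\tfrac34W^{-1/2})|\nabla\Omega|^2 .$$
We have $0\le E_w\le\frac32w^{1/2}$ and $|\mathcal Lw|\le C(1+|U|)w$. From $E_\Omega=(2+\frac32W^{-1/2})\Omega$ we get
$$-\tfrac32\Omega E_\Omega\le-\tfrac94E+\tfrac94w^{3/2},\qquad|E_\Omega f_1|\le\tfrac1{20}E+Cw^{3/2},$$
and $|E_\Omega|\le5|\Omega|$ for $r\le1$.

Finally, $\tilde F=E_\Omega F$ satisfies $|\tilde F|\le CE$. Because $\partial_zw=0$,
$$E_\Omega\partial_zF=\partial_z\tilde F-E_{\Omega\Omega}F\partial_z\Omega\le\partial_z\tilde F+(1+\tfrac34W^{-1/2})\big(|\nabla\Omega|^2+F^2\big).$$
Since $(1+W^{-1/2})F^2\le Cw^{3/2}$, adding these estimates proves (3.5). ∎

With a constant $\kappa\in(0,1)$, also to be fixed in Lemma 7, define
$$\rho=E+\kappa J^2,\qquad D=|\nabla\Omega|^2+\kappa|\nabla J|^2 .$$

## 4. Estimates in windows of length $L$

Let $L\ge100$. For $c\in\mathbb R$, *window $c$* is the moving slab $|z-ce^{s/2}|\le L$. Define
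$$\chi_c=\Big\langle\frac{z-ce^{s/2}}L\Big\rangle^{-2},\qquad[f]_c=\frac1L\int f\chi_c\,dx,\qquad m=\langle r/L\rangle^{5/4}.$$
Note that $(\partial_s+\frac x2\cdot\nabla)\chi_c\le0$ and $|\nabla\chi_c|\le\chi_c/L$.

Throughout this section we consider times at which, for some $N\ge1$,
$$[\rho+Em]_c\le N\quad\text{for every }c.\tag{B1}$$
The integral of $Em$ over any horizontal slab of thickness $R$ is then at most $CN(L+R)$.

**Conventions.** Constants $C$, and those implicit in $\lesssim$, are independent of $s,c,L,N$ and of the parameter $\sigma$ introduced in Section 5. Constants $C_N$ may depend on $N$. The symbol $o(1)$ denotes a quantity that tends to zero as $L\to\infty$ with the other parameters fixed, uniformly in time and in the window.

### Kernel bounds

For points $x,y$ with meridional coordinates $(r,z)$ and $(r',z')$, put
$$d^2=(r-r')^2+(z-z')^2,\qquad d_*^2=d^2+4rr'.$$
The average of $|x-y|^{-2}$ over the circle through $y$ is $1/(dd_*)$, and $d_*$ is comparable to $d+r'$. The Biot–Savart law gives
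$$|v(x)|\lesssim\int k(x,y)|\Omega(y)|\,dy,\qquad k=\frac{r'^2}{d(d+r')^2}.\tag{4.1}$$
For $d\le4r'$ this follows directly by averaging. For $d>4r'$, first subtract the value of the Biot–Savart kernel at the centre of the circle, which is allowed because $e_\theta$ has mean zero.

Regard $\Omega$ as a function on $\mathbb R^4\times\mathbb R$ that is radial in the first four variables. Then $U=-\partial_z(-\Delta_{\mathbb R^5})^{-1}\Omega$. For $j=0,1,2$,
$$\int_0^\pi\frac{\sin^2\vartheta\,d\vartheta}{(d^2+2rr'(1-\cos\vartheta))^{(4+j)/2}}\lesssim d^{-1-j}d_*^{-3}.$$
It follows that
$$|U(x)|\lesssim\int\frac{|\Omega(y)|}{|x-y|^2}dy,\qquad|\nabla^jU(x)|\lesssim\int\frac{|\Omega(y)|}{d^{2+j}}dy\quad(j=1,2),\tag{4.2}$$
the second for $x\notin\operatorname{supp}\Omega$. The first bound goes back to [15].

### The source along the axis

**Lemma 5.** *Let $g(z,s)=\int_{\mathbb R^2}\langle r\rangle^{-4}(1+|U|)\,dx_h$. Then*
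$$\frac1L\int g^{3/2}\chi_c\,dz\le CN .$$

*Proof.* It suffices to show that $\|g\|_{L^{3/2}(I)}\lesssim(NL)^{2/3}$ on each interval $I$ of length $2L$. Let $\Omega_0=\Omega\mathbf 1_{z\in2I}$.

By (4.2) and Hölder's inequality on dyadic slabs, the contribution of $\Omega-\Omega_0$ to $|U|$ for $z\in I$ is at most
$$C\sum_{R=2^jL,\ j\ge0}R^{-1}(NR)^{2/3}\lesssim N^{2/3}.$$

For $\Omega_0$, note that $\int_{\mathbb R^3}\langle r\rangle^{-4}|x-y|^{-2}dx\lesssim\langle r'\rangle^{-1}$. Minkowski's inequality and Young's convolution inequality in $z$ bound the contribution of $\Omega_0$ to $\|g\|_{L^{3/2}(I)}$ by
$$C\int_{\mathbb R^2}\langle r'\rangle^{-1}\|\Omega_0(y_h,\cdot)\|_{L^{3/2}}\,dy_h\lesssim\|\Omega_0\|_{3/2}\lesssim(NL)^{2/3}.\qquad∎$$

### The velocity

Let $T_x=\{y:d\le\sqrt L\}$, and put
$$A_0(x)=\int_{T_x}E\,dy,\qquad A_1(x)=\int_{T_x}(E+|\nabla\Omega|^2)\,dy .$$

**Lemma 6.** *We have*
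$$|B(x)|\lesssim\langle r\rangle^{1/2}(A_0A_1)^{1/4}+(r+\sqrt L)^{1/3}A_0^{2/3}+N^{2/3}L^{5/6}.\tag{4.3}$$
*The first term is needed only for the part $d\le1$ of the integral (4.1).*

*Proof.* The bounded field $h$ is covered by the last term. We split (4.1) into three ranges.

*The range $d\le1$.* If $r\ge4$, use $k\le1/d$, then Hölder's and Ladyzhenskaya's inequalities on the meridional unit disc. The contribution is at most
$$Cr\|\Omega\|_{L^4(dr'dz')}\lesssim r^{1/2}(A_0A_1)^{1/4}.$$
If $r<4$, then $k\lesssim1/(dd_*)$. With norms taken over the ball $|y-x|<10$, the contribution is at most
$$C\int_{|y-x|<10}\frac{|\Omega|}{|x-y|^2}dy\lesssim\|\Omega\|_2^{1/2}\|\Omega\|_6^{1/2}\lesssim(A_0A_1)^{1/4}.$$

*The range $1<d\le\sqrt L$.* The shell $R\le d<2R$ has volume at most $CR^2(r+R)$. On it, $\|k\|_3\lesssim(1+r/R)^{1/3}$. Hölder's inequality and summation over dyadic $R$ give $C(r^{1/3}+\log L)A_0^{2/3}$.

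*The range $d>\sqrt L$.* On the same shell, $r'+R$ is comparable to $r+R$. Also $\langle(r'+R)/L\rangle\le\langle r'/L\rangle(r'+R)/r'$. Hence
$$k\,m(y)^{-2/3}\lesssim R^{-1}\langle(r+R)/L\rangle^{-5/6}.$$
By Hölder's inequality and (B1), the shell contributes at most
$$C\Big(\frac{r+R}R\Big)^{1/3}\Big\langle\frac{r+R}L\Big\rangle^{-5/6}\big(N(L+R)\big)^{2/3}\lesssim(NL)^{2/3}\Big(\frac LR\Big)^{1/3}\Big\langle\frac RL\Big\rangle^{1/6}.$$
The sum over $R=2^j\sqrt L$, $j\ge0$, is at most $CN^{2/3}L^{5/6}$. ∎

### A local energy inequality

Call a smooth axisymmetric function $\varphi(x,s)\ge0$ *admissible* for window $c$ if it equals $0$ or $\chi_c$ outside a compact set in space, and
$$(\partial_s+\tfrac x2\cdot\nabla)\varphi\le0,\qquad\varphi+L|\nabla\varphi|+L^2|\nabla^2\varphi|\le C_\varphi\chi_c .$$

**Lemma 7.** *The constants $\kappa$ and $r_0$ can be fixed, independently of $N$ and $L$, so that every admissible $\varphi$ satisfies*
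$$\frac d{ds}\frac1L\int\rho\varphi+\frac1{2L}\int(\rho+D)\varphi\le\frac1L\int\rho|B||\nabla\varphi|+\frac CL\int\varphi|_{r=0}\,g\,dz+o(1)(1+[D]_c).\tag{4.4}$$
*Only the $o(1)$ depends on $C_\varphi$.*

*Proof.* Write $\mathcal R$ for any error of size $o(1)L(1+[D]_c)$. We first prove that
$$\int\varphi|G|^2\le C_1\int\varphi(E+|\nabla\Omega|^2)+\mathcal R,\tag{4.5}$$
$$\int_{r<r_0}\varphi V|\Omega J|\le C_1\varepsilon(r_0)\int\varphi\big(\Omega^2+|\nabla\Omega|^2+J^2+|\nabla J|^2\big)+\mathcal R,\tag{4.6}$$
with $C_1\ge1$ independent of $r_0$ and $\kappa$.

Let $\lambda=L^{5/6}$ and $Q_j=\{r\le\lambda,\ |z-j\lambda|\le\lambda\}$ for $j\in\mathbb Z$. By (3.3), and by (3.4) applied with a cutoff,
$$\int_{Q_j}|G|^2\lesssim\int_{2Q_j}\big(|\nabla U|^2+|\nabla^2U|^2+\langle r\rangle^{-6}\big).$$
Split $\Omega$ with a cutoff equal to $1$ on $3Q_j$ and supported in $4Q_j$. Apply (F3) to the inner part. By (4.2), the outer part contributes to $|\nabla U|+|\nabla^2U|$ on $2Q_j$ at most
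$$C\sum_{R=2^i\lambda,\ i\ge0}R^{-2}\big(N(L+R)\big)^{2/3}\lesssim\lambda^{-2}(NL)^{2/3}.$$
Therefore
$$\int_{Q_j}|G|^2\lesssim\int_{4Q_j}(E+|\nabla\Omega|^2)+N^{4/3}L^{-1/3}\lambda .$$
On $4Q_j$, the function $\varphi$ varies by at most $CC_\varphi L^{-1/6}\chi_c$. Multiplying by $\sup_{Q_j}\varphi$ and summing over $j$ proves (4.5) for the region $r\le\lambda$. The same summation, using the second bound in (3.4) for $\Omega$ and $J$, proves (4.6).

For $r>\lambda$, let $x_c=ce^{s/2}e_z$. Then $V\chi_c\lesssim\lambda^{-2}\langle|x-x_c|/L\rangle^{-2}$. The same splitting at scale $R\ge L$ gives
$$\int_{|x-x_c|<R}|\nabla U|^2\lesssim NR+(NR)^{4/3}/R\le C_NR .$$
So this region contributes at most $C_NC_\varphi\lambda^{-2}L$, which completes (4.5).

Now fix $\kappa=1/(10C_1)$, and then fix $r_0$ so that $10C_1\varepsilon(r_0)\le\kappa/10$. Integration by parts gives
$$\int\varphi\,\mathcal L\rho\ge\frac d{ds}\int\rho\varphi-\frac32\int\rho\varphi-\int\rho\big(\partial_s+(B+\tfrac x2)\cdot\nabla\big)\varphi-C\int\rho|\nabla^2\varphi|.\tag{4.7}$$
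Here we dropped the nonnegative axis term $4\pi\int\rho\varphi|_{r=0}dz$ and used $|\partial_r\varphi|/r\le|\nabla^2\varphi|$. There are no terms at infinity, because $\rho=\langle r\rangle^{-6}$ outside a compact set.

Add (3.5) to $\kappa$ times (3.6) and integrate against $\varphi$. The terms estimated in (4.5) and (4.6) cost at most $\frac15\int\varphi(\rho+D)+\mathcal R$, and $\frac{11}5-\frac32-\frac15=\frac12$.

The divergence terms and the last term of (4.7) are at most $CC_\varphi L^{-1}\int\chi_c(\rho+|G|^2)$. This is of the form $\mathcal R$, by (4.5) with $\varphi=\chi_c$.

Finally, replacing $\varphi$ by $\varphi|_{r=0}$ in $\int\varphi\langle r\rangle^{-6}(1+|U|)$ costs at most $C_\varphi L^{-1}\int\chi_cg\,dz$. By Lemma 5 this is also of the form $\mathcal R$. ∎

## 5. The bootstrap

Let $\beta_c(s)$ be the supremum of $|B|/L$ over window $c$. From now on $I$ denotes a time interval of length at most $1$. Our second bootstrap assumption is
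$$\int_I\beta_c^2\,ds\le\sigma^2\quad\text{for every }c\text{ and }I.\tag{B2}$$
Let $s_1=s_1(L)\le\infty$ be maximal such that (B1) and (B2) hold on $[s_0,s_1)$.

Initially $\rho(s_0)\le C\langle r\rangle^{-6}$, so $[\rho+Em]_c(s_0)\le C$. On bounded time intervals, $\Omega$ and $J$ are continuous with compact support, and $B$ is bounded. The suprema in (B1) and (B2) therefore depend continuously on the final time, and $s_1>s_0$ once $N$ is large. All times below lie in $[s_0,s_1)$.

Suppose $f\ge0$ and $[f]_{c'}\le A$ on $I$ for all $c'$. Then, with an absolute constant $C_*$,
$$\int_I[f|B|/L]_c\,ds\le C_*\sigma A.\tag{5.1}$$
Indeed, let $s'=\sup I$. The windows $c_j=c+jLe^{-s'/2}$ cover space throughout $I$, and $\chi_c\lesssim\langle j\rangle^{-2}\chi_{c_j}$ on window $c_j$. So the integrand is at most $CA\sum_j\langle j\rangle^{-2}\beta_{c_j}$.

**Lemma 8.** *One can fix $N$ large and $\sigma\le1/(6C_*)$ small so that, for all large $L$,*
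$$[\rho+Em]_c\le N/2,\qquad\int_IY_c\,ds\le C_N,\qquad\text{where }Y_c=1+[D+m|\nabla\Omega|^2]_c .$$

*Proof.* Take $\varphi=\chi_c$ in (4.4). By Lemma 5, for large $L$,
$$\frac d{ds}[\rho]_c+\frac14[\rho+D]_c\le[\rho|B|/L]_c+CN^{2/3}.$$
Integrating and using (5.1) gives
$$[\rho]_c+\int_I[D]_c\,ds\le C(\sigma N+N^{2/3}).\tag{5.2}$$

Next, integrate (3.5) against $m\chi_c$ as in (4.7). We have $\frac x2\cdot\nabla m\le\frac58m$ and $|\nabla^j(m\chi_c)|\lesssim L^{-j}m\chi_c$ for $j=1,2$. Also $m\langle r\rangle^{-6}\le\langle r\rangle^{-4}$. Using Lemma 5, (4.6) and $\frac{11}5-\frac32-\frac58=\frac3{40}$, we get for large $L$
$$\frac d{ds}[Em]_c+\frac3{40}[Em]_c+[m|\nabla\Omega|^2]_c\le C[Em|B|/L]_c+C[\rho+D]_c+CN^{2/3}.$$
By (5.1) and (5.2),
$$[Em]_c+\int_I[m|\nabla\Omega|^2]_c\,ds\le C(\sigma N+N^{2/3}).$$
Since $C$ is independent of $N$ and $\sigma$, the lemma follows. ∎

The constants $N$ and $\sigma$ are now fixed. It remains to improve (B2). For $0<\theta\le1$ define
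$$\mu_L(\theta)=\sup_{c,\ s<s_1(L)}[\rho\mathbf 1_{r\ge\theta L}]_c(s),\qquad\mu=\sup_{0<\theta\le1}\ \limsup_{L\to\infty}\mu_L(\theta)\le N .$$
For $x$ in window $c$, Lemma 6 yields
$$|B|/L\le\big(C_N\theta^{1/3}+o(1)\big)Y_c^{1/4}\qquad\text{if }r\le\theta L,\tag{5.3}$$
$$|B|/L\le\big(C_N\,\mu_L(\theta/2)^{1/20}+o(1)\big)Y_c^{1/4}\qquad\text{if }r\ge\theta L.\tag{5.4}$$
To check these, note that $m(x)A_0\le C_NL$ and $m(x)A_1\le C_NLY_c$. This gives (5.3). If $r\ge\theta L\ge2\sqrt L$, then also $A_0\le CL\mu_L(\theta/2)$, so
$$\langle r/L\rangle A_0=(mA_0)^{4/5}A_0^{1/5}\le C_NL\,\mu_L(\theta/2)^{1/5}.$$
Inserting this in (4.3) gives (5.4).

## 6. The vorticity stays near the axis

**Proposition 9.** $\mu=0$.

*Proof.* Split $\rho$ at $r=\theta L$. Apply (5.1) to the outer part. To the inner part apply (5.3), with the same covering by windows. Letting $L\to\infty$ and then $\theta\to0$ gives
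$$\limsup_{L\to\infty}\ \sup_{c,I}\int_I[\rho|B|/L]_c\,ds\le C_*\sigma\mu.\tag{6.1}$$

Fix $\theta\in(0,1]$, numbers $S,H\ge2$, and an integer $K\ge1$. Take any window $c$ and any time $s_*<s_1$, and put
$$\mathcal I=[\max(s_0,s_*-S),\,s_*].$$
Constants $C'$ may depend on $N,S,H$, but not on $\theta,K,L,c,s_*$.

Introduce the coordinate
$$X=(X_h,Z)=e^{(s_*-s)/2}\,\frac{x-ce^{s/2}e_z}L,\qquad R=|X_h|.$$
Every function of $X$ is annihilated by $\partial_s+\frac x2\cdot\nabla$. Let $\nu_s$ be the image of the measure $L^{-1}(\rho+D)\,dx$ under $x\mapsto X$. By Lemma 8,
$$\int_{\mathcal I}\nu_s(|Z|\le H+1)\,ds\le C'.\tag{6.2}$$
Below, $\tau$ ranges over $[-H,H]$, and $\iint$ means integration over $(\tau,s)\in[-H,H]\times\mathcal I$.

**Step 1: a scale at which the flow is slow on average.** For $\ell\le\frac12$ let $\mathcal B_\tau=\{R\le2\ell,\ |Z-\tau|\le2\ell\}$, and define
$$\tilde n(\tau,s)=\frac{\nu_s(\mathcal B_\tau)}\ell,\qquad q(\tau,s)=\frac1\ell\int_{\mathcal B_\tau}\Big(\frac{R+L^{-1/2}}\ell\Big)^{1/2}d\nu_s .$$
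By Fubini's theorem and (6.2), $\iint\tilde n\le C'$.

For each $R$, the sum of $(R/\ell)^{1/2}\mathbf 1_{R\le2\ell}$ over a dyadic sequence of $\ell$ is bounded by an absolute constant. We can therefore choose $\ell\in\{2^{-1}\theta,\dots,2^{-K}\theta\}$ such that
$$\iint q\le C'/K+o(1).\tag{6.3}$$
This $\ell$ may depend on $L,c,s_*$. It lies in a fixed finite set, so all $o(1)$ terms below remain uniform.

Let $P(\tau,s)$ be the supremum of $|B|/(\ell L)$ over $\{R\le\ell,\ |Z-\tau|\le\ell\}$. For $x$ in this set and $L$ large, the image of $T_x$ lies in $\mathcal B_\tau$, and $\xi:=(r+\sqrt L)/(\ell L)\le2$. Moreover, $\xi\le2(R(y)+L^{-1/2})/\ell$ for all $y\in T_x$. Hence
$$\xi^{1/2}\,\frac{A_1(x)}{\ell L}\le Cq .$$
Since $A_0\le A_1$, Lemma 6 gives $P\le C(q^{1/2}+q^{2/3})+o(1)$.

Define
$$\Lambda(\tau)=\int_{\mathcal I}\tilde n^{1/3}P\,ds.$$
Hölder's inequality and (6.3) give
$$\int\Lambda\,d\tau\le\Big(\iint\tilde n\Big)^{1/3}\Big(\iint P^{3/2}\Big)^{2/3}\le C'K^{-1/2}+o(1).\tag{6.4}$$

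**Step 2: most boxes exchange little mass.** Choose a smooth function $\psi(X)=\psi_1(R)\psi_2(Z)\ge0$ supported in $\{R\le1,\ |Z|\le1\}$. Require $0\le\psi_1\le1$, $\psi_1=1$ near $0$, and $\int\psi_2^3=1$. Set
$$\varphi_\tau=\frac1\ell\,\psi\Big(\frac{X-\tau e_z}\ell\Big)^3,\qquad n(\tau,s)=\frac1L\int\rho\varphi_\tau\,dx,\qquad j(\tau,s)=\frac1L\int\rho|B||\nabla\varphi_\tau|\,dx .$$
The functions $\varphi_\tau$ are admissible, with $C_\varphi$ depending only on $\theta,S,H,K$. Also $\int\varphi_\tau\,d\tau\le\mathbf 1_{|Z|\le H+1}$.

Since $|\nabla\psi^3|\le C\psi^2$, Hölder's inequality gives
$$j\le C'n^{2/3}\tilde n^{1/3}P.\tag{6.5}$$
Let $n^*(\tau)=\sup_{s\in\mathcal I}n(\tau,s)$. Integrating (4.4) for $\varphi_\tau$ gives
$$n^*\le n_0+C'(n^*)^{2/3}\Lambda .$$
Here $n_0(\tau)$ is the sum of the initial value, the time integral of the $g$-term, and the error. By (B1) and Lemmas 5 and 8, $\int n_0\,d\tau\le C'$ for large $L$. Young's inequality gives $n^*\le C'(n_0+\Lambda^3)$.

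Define the good set $\mathcal G=\{\tau\in[-H,H]:\Lambda(\tau)\le1\}$. Then $\int_{\mathcal G}n^*d\tau\le C'$. By (6.4) and (6.5),
$$\big|[-H,H]\setminus\mathcal G\big|\le C'K^{-1/2}+o(1),\tag{6.6}$$
$$\int_{\mathcal G}\int_{\mathcal I}j\,ds\,d\tau\le C'\Big(\int_{\mathcal G}n^*\Big)^{2/3}\Big(\int_{\mathcal G}\Lambda^3\Big)^{1/3}\le C'K^{-1/6}+o(1).\tag{6.7}$$

**Step 3: little mass lies outside the good boxes.** Put
$$\Psi=\int_{\mathcal G}\varphi_\tau\,d\tau,\qquad\varphi=\chi_c(1-\Psi).$$
Then $0\le\Psi\le1$, and $\varphi$ is admissible with $C_\varphi$ depending only on $\theta,S,H,K$. At time $s_*$ we have $\varphi=\chi_c$ on $\{r\ge\theta L\}$.

We integrate (4.4) over $\mathcal I$ with the factor $e^{-(s_*-s)/2}$ and estimate the three resulting terms.

*Transport.* We have
$$\frac1L\int\rho|B||\nabla\varphi|\le[\rho|B|/L]_c+\int_{\mathcal G}j\,d\tau .$$
By (6.1), (6.7) and $\sum_{i\ge0}e^{-i/2}<3$, this contributes at most $3C_*\sigma\mu+C'K^{-1/6}+o(1)$.

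*Source.* On the axis, for $|Z|\le H-1$, we have $1-\Psi=\int_{[-H,H]\setminus\mathcal G}\varphi_\tau\,d\tau$. Using (6.6) there, and the decay of $\chi_c$ elsewhere, we get
$$\frac1L\int\varphi|_{r=0}\,dz\le Ce^{S/2}/H+C'K^{-1/2}+o(1).$$
By Hölder's inequality and Lemma 5, the source contributes at most
$$C_N(e^{S/2}/H)^{1/3}+C'K^{-1/6}+o(1).$$

*Initial value.* If $\mathcal I$ has length $S$, the contribution is at most $Ne^{-S/2}$. Otherwise $\mathcal I$ starts at $s_0$. Then $\rho(s_0)\le C\langle r\rangle^{-6}$, so the initial term obeys the same bound as the source.

These estimates are uniform in $c$ and $s_*$. Since $3C_*\sigma\le\frac12$,
$$\limsup_{L\to\infty}\mu_L(\theta)\le\tfrac12\mu+Ne^{-S/2}+C_N(e^{S/2}/H)^{1/3}+C'K^{-1/6}.$$
Let $K\to\infty$, then $H\to\infty$, then $S\to\infty$, and take the supremum over $\theta$. This gives $\mu\le\mu/2$. As $\mu$ is finite, $\mu=0$. ∎

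## 7. Proof of Proposition 3

By (5.3), (5.4), Lemma 8 and Proposition 9, for every $\theta\in(0,1]$,
$$\limsup_{L\to\infty}\ \sup_{c,I}\int_I\beta_c^2\,ds\le C_N\theta^{2/3}.$$
Fix $L$ so large that (B2) holds on $[s_0,s_1)$ with $\sigma/2$ in place of $\sigma$. By Lemma 8, (B1) holds there with $N/2$ in place of $N$. Continuity forces $s_1=\infty$.

From now on, constants may depend on $L$ and $N$. By (B1), and by (5.3) and (5.4) with $\theta=1$,
$$\sup_{s,z_0}\int_{|z-z_0|\le L}E\,\langle r\rangle^{5/4}dx\le C,\qquad\sup_{c,I}\int_I\beta_c^4\,ds\le C.\tag{7.1}$$
It remains to make the velocity bound pointwise in time.

Fix an original time $t_1\in(t_0/2,0)$, and rescale the original variables parabolically so that $t_1=-1$. On $-2\le t\le-1$, these variables differ from the similarity variables by bounded factors, and each window has a fixed centre. By (7.1), $\Omega$ is bounded in $L^\infty_tL^2_x$ and $B$ is bounded in $L^4_tL^\infty_x$ on every horizontal slab of unit thickness, uniformly in $t_1$.

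Equation (3.1) reads
$$\partial_t\Omega-\Delta\Omega+(B-2e_r/r)\cdot\nabla\Omega=\partial_z(\zeta\Gamma^2/r^4)+O(1).$$
Apply (F4), rescaled to the cylinder of radius $\frac12\min(r,1)$ with vertex $(x,-1)$. Using $|\Gamma|\le M$, we obtain, in similarity variables,
$$|\Omega|\le C(1+r^{-3})\qquad\text{for }s>s_0+\log2.\tag{7.2}$$

By (7.1), the last two terms in (4.3) are uniformly bounded. For the remaining part $d\le1$ of (4.1), use $k\le1/d$ and the fact that $1/d$ is in $L^{9/5}$ of the meridional unit disc:
$$\int_{d\le1}k|\Omega|\,dy\le C\Big(\int_{d\le1}|r'\Omega|^{9/4}dr'dz'\Big)^{4/9}.$$
By (7.2), $|r'\Omega|^{9/4}\le C\langle r'\rangle^{5/4}\Omega^2r'$. So the right side is bounded, by (7.1).

Thus $B$ is uniformly bounded in similarity variables. In the original variables, $|b|\le C/\sqrt{-t}$ on $\operatorname{supp}\zeta$, which can be chosen to contain any given compact subset of $\mathcal O$. This proves Proposition 3.

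By (F2), every axis point of $\mathcal O\times\{0\}$ is regular. This contradicts the choice of the first singular time in Section 2, and proves Theorems 1 and 2. ∎

## References

1. D. G. Aronson, J. Serrin, *Local behavior of solutions of quasilinear parabolic equations*, Arch. Rational Mech. Anal. 25 (1967).
2. L. Caffarelli, R. Kohn, L. Nirenberg, *Partial regularity of suitable weak solutions of the Navier–Stokes equations*, Comm. Pure Appl. Math. 35 (1982).
3. C.-C. Chen, R. M. Strain, T.-P. Tsai, H.-T. Yau, *Lower bounds on the blow-up rate of the axisymmetric Navier–Stokes equations*, I: Int. Math. Res. Not. (2008); II: Comm. PDE 34 (2009).
4. H. Chen, D. Fang, T. Zhang, *Regularity of 3D axisymmetric Navier–Stokes equations*, Discrete Contin. Dyn. Syst. 37 (2017).
5. P. Constantin, M. Ignatova, V. Vicol, *Regularity for axisymmetric Navier–Stokes with an Euler length*, arXiv:2609.20762.
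6. G. Koch, N. Nadirashvili, G. Seregin, V. Šverák, *Liouville theorems for the Navier–Stokes equations and applications*, Acta Math. 203 (2009).
7. O. A. Ladyzhenskaya, *Unique global solvability of the three-dimensional Cauchy problem for the Navier–Stokes equations in the presence of axial symmetry*, Zap. Nauchn. Sem. LOMI 7 (1968).
8. O. A. Ladyzhenskaya, G. Seregin, *On partial regularity of suitable weak solutions to the three-dimensional Navier–Stokes equations*, J. Math. Fluid Mech. 1 (1999).
9. Z. Lei, Q. S. Zhang, *Criticality of the axially symmetric Navier–Stokes equations*, Pacific J. Math. 289 (2017).
10. S. Palasek, *A logarithmic regularity criterion for the axisymmetric Navier–Stokes equations*, arXiv:2610.29012.
11. X. Pan, *Regularity of solutions to axisymmetric Navier–Stokes equations with a slightly supercritical condition*, J. Differential Equations 260 (2016).
12. G. Seregin, *Local regularity of axisymmetric solutions to the Navier–Stokes equations*, arXiv:2006.04140.
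13. G. Seregin, V. Šverák, *On Type I singularities of the local axi-symmetric solutions of the Navier–Stokes equations*, Comm. PDE 34 (2009).
14. R. Shahmurov, *Axisymmetric Navier–Stokes with swirl: regularity and blow-up constraints*, arXiv:2610.24142.
15. T. Shirota, T. Yanagisawa, *Note on global existence for axially symmetric solutions of the Euler system*, Proc. Japan Acad. Ser. A 70 (1994).
16. M. R. Ukhovskii, V. I. Yudovich, *Axially symmetric flows of ideal and viscous fluids filling the whole space*, J. Appl. Math. Mech. 32 (1968).
17. D. Wei, *Regularity criterion to the axially symmetric Navier–Stokes equations*, J. Math. Anal. Appl. 435 (2016).
18. Q. S. Zhang, *On partial type I solutions to the axially symmetric Navier–Stokes equations*, arXiv:2604.07785.
19. Z. Zhang, *A pointwise regularity criterion for axisymmetric Navier–Stokes system*, J. Math. Anal. Appl. 461 (2018).
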